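\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb}
\newenvironment{st}[1]{\par\medskip\noindent{\bf #1}\ \itshape}{\par\medskip}
\newcommand{\pf}{\par\noindent{\it Proof}\quad}
\newcommand{\QED}{\quad Q.E.D.\par\medskip}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\g}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\tX}{\tilde X}
\newcommand{\bP}{\bar P}
\newcommand{\La}{\Lambda}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\re}{\operatorname{Re}}
\begin{document}

\title{\sf The Jantzen filtrations and the reducibility of parabolically induced representations of real reductive groups}
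\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Jantzen filtration of a representation of a real reductive group, parabolically induced from an arbitrary irreducible representation, has completely reducible layers. We use this to reduce the reducibility problem to maximal parabolic subgroups and to the most singular parameters. For degenerate principal series of complex groups with birational moment map, we obtain a complete irreducibility criterion.
\end{abstract}

\section*{\S\,0.\quad Introduction}

We study the submodules of $\Ind_P\sigma$. Here $P$ is any parabolic subgroup of a real reductive group, and $\sigma$ is any irreducible admissible representation of its Levi factor. In particular, all degenerate principal series are included, at all parameters.

It has long been expected that induced modules are governed by maximal parabolic subgroups. For the irreducibility of generalized Verma modules this is the criterion of [Jantzen 1977]. Matumoto classified the homomorphisms between scalar generalized Verma modules in the maximal parabolic case, with a view to embeddings into degenerate principal series. He proposed that they generate the homomorphisms in general ([Matumoto 2006], [Matumoto 2014]). For real groups, [Speh-Vogan 1980] settles the reducibility problem when $\sigma$ is a discrete series twisted by a character. For general $\sigma$, [Luo 2019] proposes a criterion of this kind for $p$-adic groups.

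The arguments for Verma modules and standard modules begin with the existence of a unique irreducible quotient. A general induced representation has no such quotient. We show that the Jantzen filtration supplies a substitute.

\medskip
{\it The Jantzen filtration of $\Ind_P\sigma$, defined by the long intertwining operator, always has completely reducible layers} (Theorem 1.4.1).
\medskip

The reduction to maximal parabolic subgroups is Theorem 1.4.3. Theorem 5.1.1 expresses the reducibility of degenerate principal series of complex groups through the scalar generalized Verma modules for maximal parabolic subalgebras. We do not treat Matumoto's hypothesis on homomorphisms. Nor do we count the summands of a completely reducible induced representation at the most singular parameters.

For Verma modules and standard Harish-Chandra modules, semisimplicity of the layers is the Jantzen conjecture, proved in [Beilinson-Bernstein 1993]. It was refined or extended in [Xiao 2021], [Davis-Vilonen 2022] and [Eberhardt-Romanov 2024]. The geometric argument there treats a $!$-extension across a divisor at a dominant parameter. It applies to $\Ind_P\sigma$ when the inducing parameter is sufficiently dominant, a condition which excludes the singular degenerate series. Jantzen filtrations in non-dominant position appear in [Andersen-Lauritzen 2003] for twisted Verma modules, in [Fujita-Hernandez 2024] for products of fundamental modules of quantum loop algebras, and in [Droschl 2026] for $p$-adic general linear groups. The last two papers use hyperbolic localization on quiver varieties. Our method is different, and has three ingredients.

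(1)\quad Intertwining functors

We move to the dominant parameter by the functors of [Beilinson-Bernstein 1983]. Then $\Ind_P\sigma$ is obtained from a sheaf extended by $!$ across one divisor and by $*$ across another. For the opposite parabolic subgroup the two are exchanged.

(2)\quad A mixed Mellin transform

The two divisors turn out to be the zeros and the poles of the function which produces the deformation. Hence both representations come from a single semisimple sheaf on $Z\times\Gm$, extended by $!$ at one end of $\Gm$ and by $*$ at the other. For $Z$ a point this is the fibre functor of [Katz 2012], and we owe the idea to that book.

(3)\quad Kashiwara's conjecture

The layers are then read off from the nearby cycles at $0$ and $\infty$. Their semisimplicity follows from theorems of Drinfeld and Mochizuki, with no reality assumption on $\sigma$.

\medskip
The results are stated in \S1, and the geometric theorem is proved in \S2. In \S3 we localize the induced representations. The main theorems are proved in \S4, and \S5 is devoted to complex groups.

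\section*{\S\,1.\quad Notations and Preliminaries}

\subsection*{1.1\quad Groups and induced representations}

Let $G$ be a connected complex reductive group, and $G_{\mathbb R}$ a finite cover of an open subgroup of a real form of $G$. Let $\theta$ be a Cartan involution and $K$ the complexified maximal compact subgroup. The map $K\to G^\theta$ has finite kernel and open image. A representation means a $(\g,K)$-module of finite length.

Let $P=LU$ be the complexification of a real parabolic subgroup, with $\theta(P)=\bP=L\bar U$. Let $K_L$ be the preimage of $L$ in $K$, and $\fa$ the $(-1)$-eigenspace of $\theta$ in the center of $\fl$. For $\nu\in\fa^*$, let $\C_\nu$ be the $(\fl,K_L)$-module on which $\fl$ acts by $\nu$ and $K_L$ acts trivially.

Fix a maximal torus and a Borel subgroup $T\subset B_L\subset L$, and put $B=B_LU=TN$. The positive roots are $\Delta^+=\Delta_L^+\cup\Delta(\fu)$, and accordingly $\rho=\rho_L+\rho_P$. The Weyl groups are $W$ and $W_L$. Normalized induction is exact and faithful, and is characterized by
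\[
\Hom_{\g,K}(V,\Ind_P\tau)=\Hom_{\fl,K_L}(V/\fu V,\ \tau\otimes\C_{\rho_P}).
\]
As a $K$-module, $\Ind_P\tau$ is induced from $\tau|_{K_L}$.

We fix an irreducible $(\fl,K_L)$-module $\sigma$. We write its infinitesimal character as $-\lambda$, with $\re\lambda$ dominant for $\Delta_L^+$. Let $\Sigma(P)$ be the set of reduced roots of $\fa$ in $\fu$. For $\alpha\in\Sigma(P)$, let $L_\alpha$ be the centralizer of $\ker\alpha$. Then $P\cap L_\alpha$ comes from a maximal real parabolic subgroup of $L_\alpha$. We put
\[
I_\alpha=\Ind_{P\cap L_\alpha}^{L_\alpha}\sigma .
\]

\subsection*{1.2\quad Lattices}

Let $R=\C[[t]]$, and consider a $\C$-linear abelian category whose objects have finite length. A {\it lattice} is a projective system $\La=(\La_n)_{n\ge1}$, where $\La_n$ carries a flat action of $R/t^n$ and $\La_{n+1}/t^n\La_{n+1}=\La_n$. We work in the abelian category of pro-objects. There $t$ is injective on $\La$, and $\La/t\La=\La_1$.

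A {\it rational isomorphism} $\La\to\La'$ is $t^{-m}$ times an injective $R$-linear morphism whose cokernel is killed by a power of $t$. Given one, we regard $\La$ and $\La'$ as subobjects of a common lattice. The {\it Jantzen filtration} $J^k$ $(k\in\mathbb Z)$ of $\La_1$ is the image of $\La\cap t^k\La'$. Its layers are
\[
\gr^k(\La,\La')=\frac{\La\cap t^k\La'}{(\La\cap t^{k+1}\La')+(t\La\cap t^k\La')}\ \cong\ \gr^{-k}(\La',\La).\tag{1.1}
\]
In particular $\La_1$ and $\La_1'$ have the same composition factors. Exact functors preserve all these constructions.

\subsection*{1.3\quad Intertwining operators}

Fix a rational $\xi\in\fa^*$ which is strictly positive on $\Sigma(P)$. Rescaling $\xi$ does not affect what follows. So we assume $\xi=2\xi_0$, where $\xi_0$ is an algebraic character of $L$. For a real parabolic subgroup $P'$ with Levi factor $L$, we consider the lattice
\[
\La_{P'}=\Ind_{P'}(\sigma\otimes\C_{t\xi}).
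\]

We use the following facts on the standard intertwining operators $A(P''|P')$ ([Vogan-Wallach 1990], [Wallach 1992] Chapter 10). They are meromorphic in $t$ and generically invertible on each $K$-type. The long operator $A(\bP|P)$ is a product of operators between adjacent parabolic subgroups, one for each $\alpha\in\Sigma(P)$. The factor for $\alpha$ is induced from the long operator of $I_\alpha$.

Since $\La_{P'}$ is generated by finitely many $K$-types, these operators are rational isomorphisms. The {\it Jantzen filtration of $\Ind_P\sigma$} is the one attached to $A(\bP|P):\La_P\to\La_{\bP}$.

\begin{st}{Lemma 1.3.1}
(1) Let $\re t_0$ be large. Then $\Ind_P(\sigma\otimes\C_{t_0\xi})$ has a unique irreducible quotient $J$, and $J$ is the unique irreducible submodule of $\Ind_{\bP}(\sigma\otimes\C_{t_0\xi})$. Every nonzero homomorphism from the former to the latter has image $J$.

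(2) Any rational isomorphism $\La_P\to\La_{\bP}$ is a multiple of $A(\bP|P)$ by an element of $\C((t))^\times$.
\end{st}

\pf
(1) Write $\sigma$ as a Langlands quotient for $L$. By induction in stages, the first module is a quotient of a standard module for $G$, and the second is a submodule of the opposite standard module. The Langlands quotient $J$ has multiplicity one in these modules. The assertions follow.

(2) By (1), $\Ind_P(\sigma\otimes\C_{t_0\xi})$ is irreducible if $\re t_0$ is large and $A(\bP|P)$ is bijective at $t_0$. The last condition excludes only countably many $t_0$. Take the sum of finitely many isotypic components for $K$. At such a $t_0$, the Hecke algebra of $(\g,K)$ spans all linear endomorphisms of this space. The action is polynomial in $t$, so the same holds over $\C((t))$. Hence the endomorphisms of $\La_P[1/t]$ are scalars.\QED

\subsection*{1.4\quad Statements of the main results}

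\begin{st}{Theorem 1.4.1}
(1) Every layer of the Jantzen filtration of $\Ind_P\sigma$ is completely reducible.

(2) If $\lambda$ is rational, this filtration is the weight filtration described in 4.1, up to a shift. In particular, up to a shift it is independent of $\xi$.
\end{st}

The first nonzero layer is the image of the leading Laurent coefficient of $A(\bP|P)$. So Langlands' lemma extends in the following form.

\begin{st}{Corollary 1.4.2}
The leading coefficient of $A(\bP|P)$ at $t=0$ has completely reducible image. If this coefficient is injective, then $\Ind_P\sigma$ is completely reducible.
\end{st}

Let $\delta_\alpha$ be the difference between the largest and the smallest index of a nonzero Jantzen layer of $I_\alpha$. Let $M\supset L$ be the centralizer of
\[
\{H\in\fa\mid \beta(H)=0\ \text{for every root $\beta$ with}\ \langle\lambda,\beta^\vee\rangle=0\}.
\]
We call $M$ the {\it singular Levi subgroup}. If $\lambda$ is regular, then $M=L$.

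\begin{st}{Theorem 1.4.3}
(1) The Loewy length of $\Ind_P\sigma$ is at most $1+\sum_{\alpha\in\Sigma(P)}\delta_\alpha$.

(2) If every $I_\alpha$ is irreducible, then $\Ind_P\sigma$ is completely reducible.

(3) $\Ind_P\sigma$ is irreducible if and only if every $I_\alpha$ and $\Ind_{P\cap M}^M\sigma$ are irreducible. In particular, for regular $\lambda$ it is irreducible if and only if every $I_\alpha$ is.
\end{st}

{\bf Remark}\quad The condition on $M$ cannot be dropped. For $SL(4,\mathbb R)$, consider the principal series with characters $(1,\mathrm{sgn},\chi,\chi\,\mathrm{sgn})$, where $\chi$ is generic and unitary. It is reducible, although every $I_\alpha$ is irreducible.

\section*{\S\,2.\quad A mixed Mellin transform}

\subsection*{2.1\quad Semisimple perverse sheaves}

Sheaves have complex coefficients and all functors are derived. We write $H^i$ for perverse cohomology. The following theorem was conjectured by Kashiwara.

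\begin{st}{Theorem 2.1.1} {\rm ([Mochizuki 2007]; [Drinfeld 2001] with [Gaitsgory 2007])}
Let $F$ be a semisimple perverse sheaf on a complex variety.

(1) If $p$ is a projective morphism, each $H^ip_*F$ is semisimple.

(2) The graded pieces of the monodromy filtration on the nearby cycles of $F$ along a regular function are semisimple.
\end{st}

Let $z^t$ be the system of rank one local systems over $R/t^n$ on $\Gm$ with monodromy $e^{2\pi it}$.

\begin{st}{Lemma 2.1.2} {\rm ([Beilinson 1987])}
Let $h$ be a regular function, $j$ the inclusion of $\{h\ne0\}$, and $F$ a perverse sheaf on this set. The morphism of lattices $j_!(F\otimes h^*z^t)\to j_*(F\otimes h^*z^t)$ is injective. Its cokernel is the unipotent nearby cycle sheaf of $F$, on which $t$ acts by a nonzero multiple of the logarithm of the monodromy.
\end{st}

\subsection*{2.2\quad The transform}

Let $Z$ be a variety. Let $q:Z\times\Gm\to Z$ and $\bar q:Z\times\PP^1\to Z$ be the projections, and $F$ a perverse sheaf on $Z\times\Gm$. For $a,b\in\{!,*\}$, extend $F\otimes z^t$ to $Z\times\PP^1$ by $a$ at $0$ and by $b$ at $\infty$. Let $\La_{ab}(F)$ be the image of this extension under $\bar q_*$.

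\begin{st}{Lemma 2.2.1}
The functors $\La_{!*}$ and $\La_{*!}$ are $t$-exact, so they take perverse sheaves to lattices. They commute with proper direct images in $Z$. They vanish on sheaves pulled back from $Z$.
\end{st}

\pf
The extensions across $0$ and $\infty$ are $t$-exact. We can compute $\La_{!*}$ as a $*$-direct image from $Z\times(\PP^1-\{\infty\})$, and also as a $!$-direct image from $Z\times(\PP^1-\{0\})$. Both are affine over $Z$. By Artin's theorem, $\La_{!*}$ is right and left $t$-exact. The second assertion is clear. The third follows from the K\"unneth formula, because the mixed extension of a local system on $\Gm$ has no cohomology on $\PP^1$. The case of $\La_{*!}$ is symmetric.\QED

\begin{st}{Proposition 2.2.2}
Let $F$ be semisimple. There is a canonical rational isomorphism from $\La=\La_{!*}(F)$ to $\La'=\La_{*!}(F)$, and each $\gr^k(\La,\La')$ is semisimple. If $F$ underlies a pure Hodge module of weight $m$, then $\gr^k(\La,\La')$ is pure of weight $m-k$.
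\end{st}

\pf
By Lemma 2.2.1 we may discard the simple summands pulled back from $Z$. Then $H^1q_!F=0=H^{-1}q_*F$ by [Beilinson-Bernstein-Deligne 1982] 4.2.6. So $q_!F$ and $q_*F$ are perverse, and $\La_-=\La_{!!}(F)$ and $\La_+=\La_{**}(F)$ are lattices.

Let $\Psi_0$ and $\Psi_\infty$ be the unipotent nearby cycles of $F$ at $0$ and $\infty$. Apply Lemma 2.1.2 at both points and push forward. We obtain inclusions $\La_-\subset\La,\La'\subset\La_+$ with
\[
\La'/\La_-=\Psi_0,\qquad \La/\La_-=\Psi_\infty,\qquad \La_+/\La_-=\Psi_0\oplus\Psi_\infty .
\]
This gives the rational isomorphism. It also shows that $\La\cap\La'=\La_-$ and $\La+\La'=\La_+$.

Let $k\ge1$. For $i\ge0$ we have $\La\cap t^i\La'=\La_-\cap t^i\La'$. So division by $t^k$ identifies (1.1) with the subquotient
\[
\ker t^k/(\ker t^{k-1}+t\ker t^{k+1})
\]
of $\Psi_0$. This is a primitive part for the monodromy filtration, and it is semisimple by Theorem 2.1.1 (2). For $k\le-1$ we exchange $\La$ and $\La'$ by (1.1), and use $\Psi_\infty$.

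It remains to treat $k=0$. We claim that
\[
\La_-\cap t\La_+=(\La\cap t\La')+(t\La\cap\La').
\]
Indeed, if $tx+tx'\in\La\cap\La'$ with $x\in\La$ and $x'\in\La'$, then $tx\in\La'$ and $tx'\in\La$. The other inclusion is clear. Therefore $\gr^0$ is the image of $\La_-/t\La_-\to\La_+/t\La_+$, that is, of $q_!F\to q_*F$. This morphism factors through $H^0\bar q_*\bar F$, where $\bar F$ is the intermediate extension of $F$. So $\gr^0$ is semisimple by Theorem 2.1.1 (1).

In the Hodge case the whole construction takes place in mixed Hodge modules ([Saito 1990]), with $t$ of weight $-2$. The object $H^0\bar q_*\bar F$ is pure of weight $m$. On the cokernels $\Psi_0$ and $\Psi_\infty$, the weight filtration is the monodromy filtration centered at $m+1$. So the primitive part belonging to Jordan blocks of size $|k|$ has weight $m+|k|$. For $k<0$, the layer $\gr^k$ is this primitive part. For $k>0$, it is this primitive part multiplied by $t^k$. In both cases the weight is $m-k$.\QED

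\subsection*{2.3\quad Two divisors}

Let $s_0,s_\infty$ be sections of a line bundle on a variety $Y$, with zero sets $D_0,D_\infty$. Put $Y^\circ=Y-(D_0\cup D_\infty)$ and $\varphi=s_0/s_\infty:Y^\circ\to\Gm$.

Let $E$ be a perverse sheaf on $Y^\circ$. There are two ways to extend it by $!$ across $D_0$ and by $*$ across $D_\infty$:
\[
(Y-D_0\hookrightarrow Y)_!\,(Y^\circ\hookrightarrow Y-D_0)_*E\ \longrightarrow\
(Y-D_\infty\hookrightarrow Y)_*\,(Y^\circ\hookrightarrow Y-D_\infty)_!E.\tag{2.1}
\]
By adjunction there is a unique such morphism which is the identity on $Y^\circ$. We call $E$ {\it transversal} if (2.1) is an isomorphism, and so is the analogous morphism with $0$ and $\infty$ exchanged. We denote the resulting perverse sheaves by $E^{(!,*)}$ and $E^{(*,!)}$. The first entry refers to $D_0$.

Transversality is stable under extensions. So if $E$ is transversal, so is each term of $E_t=E\otimes\varphi^*z^t$.

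\begin{st}{Theorem 2.3.1}
Let $E$ be semisimple and transversal, and let $p:Y\to Z$ be projective. Then $H^0p_*E_t^{(!,*)}$ and $H^0p_*E_t^{(*,!)}$ are lattices. There is a canonical rational isomorphism between them, and its Jantzen layers are semisimple.

If $E$ underlies a pure Hodge module of weight $m$, then $J^k=W_{m-k}H^0p_*E^{(!,*)}$.
\end{st}

\pf
Let $\gamma:Y^\circ\to Y\times\Gm$ be the graph of $\varphi$. It is an affine immersion. Let $\bar E$ be either $\gamma_!E$ or the intermediate extension $\gamma_{!*}E$. We first prove
\[
E_t^{(!,*)}\cong\La_{!*}(\bar E).\tag{2.2}
\]

On $Y-D_0$, the function $\varphi$ extends to a morphism to $\PP^1-\{0\}$, with $\varphi^{-1}(\infty)=D_\infty-D_0$. Hence the restriction of $\La_{!*}(\bar E)$ to $Y-D_0$ is the $*$-extension of $E_t$. Likewise, its restriction to $Y-D_\infty$ is the $!$-extension of $E_t$. By adjunction, the isomorphism (2.1) for $E_t$ factors through $\La_{!*}(\bar E)$. Thus
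\[
\La_{!*}(\bar E)=E_t^{(!,*)}\oplus C,
\]
where $C$ is a system of perverse sheaves supported on $D_0\cap D_\infty$.

Suppose $\bar E=\gamma_!E$. Fix $x\in D_0\cap D_\infty$ and work modulo $t^n$. On $\{x\}\times\PP^1$, the mixed extension of $\bar E\otimes z^t$ is supported at $\infty$. Its stalk there is, up to a shift, the cone of the monodromy minus the identity on the nearby cycles. So the stalk of $\La_{!*}(\bar E)$ at $x$ has Euler characteristic zero. The stalk of $E_t^{(!,*)}$ at $x$ vanishes. Therefore every stalk of $C$ has Euler characteristic zero. A nonzero perverse sheaf has nonzero Euler characteristic at a general point of its support, so $C=0$.

Since $\gamma_!E\to\gamma_{!*}E$ is surjective and $\La_{!*}$ is exact, the split injection $E_t^{(!,*)}\to\La_{!*}(\gamma_{!*}E)$ is surjective too. This proves (2.2). Symmetrically, $E_t^{(*,!)}\cong\La_{*!}(\gamma_{!*}E)$.

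Put $F=H^0(p\times1)_*\gamma_{!*}E$. It is semisimple by Theorem 2.1.1, and pure of weight $m$ in the Hodge case. By Lemma 2.2.1, the two objects in the theorem are $\La_{!*}(F)$ and $\La_{*!}(F)$. All the morphisms used lift to mixed Hodge modules when $E$ does. Proposition 2.2.2 completes the proof.\QED

{\bf Remark}\quad The construction involves no choices. So the rational isomorphism is $K$-equivariant if $K$ acts on all the data.

\section*{\S\,3.\quad Localization of induced representations}

\subsection*{3.1\quad The base affine space}

Put $X=G/B$ and $\tX=G/N$, with projection $\pi:\tX\to X$. The torus $T$ acts on $\tX$ on the right. For a $\mathcal D$-module $\cN$ on $\tX$, let $\cN[\mu]$ be the generalized eigensheaf of $\pi_*\cN$ of weight $\mu$ for this action of $\operatorname{Lie}T$.

Let $\cM(\lambda)$ be the category of coherent $K$-equivariant $\mathcal D$-modules for which $\pi_*\cN$ is the sum of the $\cN[\mu]$ with $\mu\in\lambda-\rho+X^*(T)$. It depends only on $\lambda$ modulo $X^*(T)$. Its objects are regular holonomic, and we identify them with perverse sheaves. An object is semisimple if and only if the underlying $\mathcal D$-module is. Put
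\[
\Gamma_\lambda(\cN)=\Gamma(X,\cN[\lambda-\rho]).
\]

\begin{st}{Theorem 3.1.1} {\rm ([Beilinson-Bernstein 1981], [Beilinson-Ginzburg 1999])}
Let $\re\lambda$ be dominant. Then $\Gamma_\lambda$ has no higher cohomology on $\cM(\lambda)$, and it sends a simple object to an irreducible representation or to zero. Every irreducible representation with infinitesimal character $-\lambda$ arises in this way. If $\lambda$ is also regular, $\Gamma_\lambda$ is an equivalence onto the category of representations with generalized infinitesimal character $-\lambda$.
\end{st}

We write $\tX_L$, $\cM_L(\lambda)$ and $\Gamma^L_\lambda$ for the same objects for $(L,K_L)$.

\subsection*{3.2\quad Intertwining functors}

For $w\in W$ with representative $\dot w$, put
\[
Z_w=\{(gN,hN)\mid g^{-1}h\in N\dot wN\}.
\]
The two projections $p_1,p_2:Z_w\to\tX$ are affine space bundles. With $p_1^\dagger$ the $t$-exact inverse image, define
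\[
R_w^*=p_{2*}p_1^\dagger,\qquad R_w^!=p_{2!}p_1^\dagger .
\]
On complexes with cohomology in the categories $\cM(\lambda)$, these functors do not depend on $\dot w$ up to isomorphism. They have the following properties ([Beilinson-Bernstein 1983]; see [Davis-Mason-Brown 2025] \S3 for the monodromic setting).
\begin{itemize}
\item If $\ell(ww')=\ell(w)+\ell(w')$, then $R^*_{ww'}=R^*_{w'}R^*_w$ and $R^!_{ww'}=R^!_{w'}R^!_w$.
\item The adjoint functors $R_w^!$ and $R^*_{w^{-1}}$ are inverse to each other.
\end{itemize}

The next lemma is also due to Beilinson and Bernstein. We include a proof, because we need it for generalized eigenvalues.

\begin{st}{Lemma 3.2.1}
Let $\re\lambda$ be dominant, and let $\cN$ be a complex with cohomology in $\cM(\lambda)$. There is a natural $(\g,K)$-equivariant isomorphism $R\Gamma_\lambda(\cN)\cong R\Gamma_{w^{-1}\lambda}(R_w^*\cN)$.
\end{st}

\pf
Using a reduced expression, it suffices to treat a simple reflection $w=s_\beta$, assuming only that $\re\langle\lambda,\beta^\vee\rangle\ge0$. The morphism constructed below is natural, so we may assume that $\cN$ is a module.

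We have $Z_w=G/(N\cap\dot wN\dot w^{-1})$. The fibres of $p_1$ and $p_2$ are the orbits of the right actions of the root vectors $e_\beta$ and $e_{-\beta}$. Let $\mathcal H$ be the direct image on $X$ of the $\mathcal O$-module inverse image $p_1^*\cN$. The $\mathfrak{sl}_2$-triple of $\beta$ acts on $\mathcal H$. The operator $e_\beta$ is locally nilpotent, with kernel $\pi_*\cN$.

Put $\mu=\lambda-\rho$. Trivialize the relative de Rham complex of $p_2$ by the invariant form dual to $e_{-\beta}$. Since $w(\mu+\beta)=w\lambda-\rho$, the complex $R\Gamma_{w\lambda}(R_w^*\cN)$ is the hypercohomology of
\[
e_{-\beta}:\mathcal H[\mu+\beta]\longrightarrow\mathcal H[\mu],
\]
placed in degrees $-1$ and $0$. The inclusion $\cN[\mu]\subset\mathcal H[\mu]$ gives an equivariant morphism to this complex.

Consider $\ker e_\beta^{k+1}/\ker e_\beta^k$ in weight $\mu+\beta$. On it, $e_\beta e_{-\beta}$ has the single generalized eigenvalue
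\[
(k+1)\bigl(\langle\lambda,\beta^\vee\rangle+1+k\bigr)\neq0 .
\]
So $e_\beta e_{-\beta}$ is bijective on $\mathcal H[\mu+\beta]$. Hence $e_{-\beta}$ is injective there, and $\mathcal H[\mu]=\cN[\mu]\oplus e_{-\beta}\mathcal H[\mu+\beta]$. The morphism is therefore a quasi-isomorphism.\QED

\subsection*{3.3\quad The two lattices}

Let $v$ be a highest weight vector of the irreducible $G$-module with highest weight $\xi_0$. Let $f(g)$ be the coefficient of $v$ in $\theta(g)^{-1}gv$. Then $f$ is a $K$-invariant regular function on $\tX$ of right weight $\xi$.

We have $f(g)\ne0$ exactly when $gPg^{-1}$ and its image under $\theta$ are opposite. Such parabolic subgroups form the open $K$-orbit $K/K_L$ in $G/P$. Thus
\[
\tX^\circ=\{f\ne0\}=K\times^{K_L}\tX_L,\qquad \tX_L=P/N.
\]
Let $j:\tX^\circ\to\tX$ be the inclusion.

For $\nu\in\fa^*$, let $e^\nu$ be the rank one connection on $\tX_L$ generated by a $K_L$-invariant section of right weight $\nu$. This section has weight $-\nu$ for the left action of $\fl$. For $S\in\cM_L(\lambda)$, let $\cS$ be the $K$-equivariant module on $\tX^\circ$ whose restriction to $\tX_L$ is $S\otimes e^{-\rho_P}$.

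\begin{st}{Lemma 3.3.1}
If $\re\lambda$ is dominant for $\Delta_L^+$, then $R\Gamma_\lambda(j_*\cS)\cong\Ind_P\Gamma_\lambda^L(S)$, naturally in $S$.
\end{st}

\pf
Put $\tau=\Gamma^L_\lambda(S)\otimes\C_{\rho_P}$. This is the space of sections of $S\otimes e^{-\rho_P}$ of weight $\lambda-\rho$. The morphism $j$ and the variety $K/K_L$ are affine. So, by Theorem 3.1.1 for $L$, the left side is concentrated in degree zero and is the $K$-module induced from $\tau$.

Restriction of sections to $P/N$ is a $(\mathfrak p,K_L)$-map onto $\tau$, and $\fu$ acts trivially on $P/N$. Frobenius reciprocity gives a $(\g,K)$-map to the right side. On the underlying $K$-modules it is the identification just described.\QED

From now on, $S$ is a simple object with $\Gamma_\lambda^L(S)=\sigma$. Put $\cS_t=\cS\otimes f^{-t}$. Its restriction to $\tX_L$ is $S\otimes e^{-\rho_P-t\xi}$. So Lemma 3.3.1 gives
\[
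\La_P=R\Gamma_\lambda(j_*\cS_t).\tag{3.1}
\]

We make the same construction for $\bP$. Let $w_P=w_Lw_0$, where $w_L$ and $w_0$ are the longest elements of $W_L$ and $W$. Then $\dot w_PB\dot w_P^{-1}=B_L\bar U$. Embed $\tX_L$ in $\tX$ by $l\mapsto l\dot w_PN$, and let $j'$ be the inclusion of its $K$-saturation. Let $\cS'_t$ be the equivariant module which restricts to $S\otimes e^{\rho_P-t\xi}$. Then
\[
\La_{\bP}=R\Gamma_{w_P^{-1}\lambda}(j'_*\cS'_t).\tag{3.2}
\]

The next lemma compares the two constructions. It is in the spirit of the second adjointness discussed in [Chen-Gaitsgory-Yom Din 2017].

\begin{st}{Lemma 3.3.2}
$R^!_{w_P^{-1}}\,j'_*\cS'_t\cong j_!\cS_t$.
\end{st}

\pf
The two sides do not change if we keep $S$ and add an element of $X^*(T)$ to $\lambda$. First add an element which makes $\re\lambda$ strictly dominant for $L$, and then add a large multiple of $\xi$. The second step twists $\sigma$ by a large negative multiple of $\xi$. So we may assume that $\re\lambda$ is strictly dominant for $G$, and that Lemma 1.3.1 (1) applies to $\sigma$ with $P$ and $\bP$ exchanged. Now $\Gamma_\lambda$ is an equivalence.

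Let $\cN$ be the left side. By Lemma 3.2.1 and (3.2), $\cN$ is the lattice corresponding to $\La_{\bP}$. A suitable multiple of $A(P|\bP)$ gives a morphism $a:\cN\to j_*\cS_t$ which is nonzero modulo $t$.

The unique simple subobject of $j_*\cS$ is $j_{!*}\cS$, and all its other composition factors are supported on $\{f=0\}$. By Lemma 1.3.1, $j_{!*}\cS$ is the unique simple quotient of $\cN_1$, and it is the image of $a$ modulo $t$. Moreover, $\cN_1$ and $j_*\cS$ have the same composition factors. So $j^*a$ is an isomorphism modulo $t$, and hence an isomorphism.

By adjunction, its inverse gives $b:j_!\cS_t\to\cN$. The composite $ab$ is the canonical morphism, so $b$ is injective by Lemma 2.1.2. Modulo $t$, the cokernel of $b$ is a quotient of $\cN_1$ supported on $\{f=0\}$, and so it is zero. Thus $b$ is an isomorphism.\QED

Let $y\in W$ be the shortest element such that $\lambda_0=y^{-1}\lambda$ has dominant real part. Then
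\[
\{\beta\in\Delta^+\mid y^{-1}\beta<0\}=\{\beta\in\Delta^+\mid\re\langle\lambda,\beta^\vee\rangle<0\}\subset\Delta(\fu).\tag{3.3}
\]
In particular, $y^{-1}$ is the shortest element of $y^{-1}W_L$.

\begin{st}{Proposition 3.3.3}
$\La_P=\Gamma_{\lambda_0}(H^0R_y^!\,j_*\cS_t)$ and $\La_{\bP}=\Gamma_{\lambda_0}(H^0R_y^*\,j_!\cS_t)$.
\end{st}

\pf
Apply Lemma 3.2.1 to $\lambda_0$, $w=y^{-1}$ and $\cN=R_y^!j_*\cS_t$. With (3.1) and the exactness of $\Gamma_{\lambda_0}$, this gives the first formula.

Put $x=w_P^{-1}y$. In the same way, (3.2) gives $\La_{\bP}=\Gamma_{\lambda_0}(H^0R_x^!j'_*\cS'_t)$. The positive roots made negative by $w_P^{-1}$ are those of $\Delta(\fu)$. So (3.3) shows that the lengths add in $w_P^{-1}=xy^{-1}$. Hence $R_x^!=R_y^*R^!_{w_P^{-1}}$, and Lemma 3.3.2 gives the second formula.\QED

\section*{\S\,4.\quad Proofs of the main results}

\subsection*{4.1\quad Proof of Theorem 1.4.1}

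We put the two lattices of Proposition 3.3.3 into the form of Theorem 2.3.1. Let
\[
Y=\{(gB,hN)\in X\times\tX\mid h^{-1}g\in\overline{By^{-1}B}\},
\]
and let $p:Y\to\tX$ be the second projection. It is projective. The map $(gN,hN)\mapsto(gB,hN)$ identifies $Z_y$ with the open subset of $Y$ where $h^{-1}g\in By^{-1}B$.

Let $v^*$ be the weight vector of the dual module with $\langle v^*,\dot y^{-1}v\rangle=1$. Put
\[
s_0=\langle v^*,h^{-1}gv\rangle^2,\qquad s_\infty=f(g).
\]

{\bf Claim 1}\quad {\it $s_0$ and $s_\infty$ are sections of one line bundle on $Y$. We have $Y-D_0=Z_y$, and $\varphi=(f\circ p_1)^{-1}$ on $Y^\circ$.}

\medskip
{\it Proof of Claim 1}\quad
Suppose $h^{-1}g\in BwB$ with $w\le y^{-1}$. Then $h^{-1}gv$ is a nonzero multiple of $\dot wv$ plus vectors of higher weight. Also $w\xi_0\ge y^{-1}\xi_0$. So the component of weight $y^{-1}\xi_0$ is not changed by the left action of $N$, and it is nonzero exactly when $w\xi_0=y^{-1}\xi_0$.

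The stabilizer of $\xi_0$ is $W_L$, and $y^{-1}$ is the shortest element of its coset. So the last condition means $w=y^{-1}$. Both $s_0$ and $s_\infty$ have right weight $\xi$ in $g$, and $s_0=1$ when $h^{-1}g\in N\dot y^{-1}N$. The claim follows.\quad$\Box$

\medskip
Thus $Y^\circ=p_1^{-1}(\tX^\circ)$. Let $E=p_1^\dagger\cS$. It is semisimple, because $p_1$ is smooth with connected fibres.

\medskip
{\bf Claim 2}\quad {\it $E$ is transversal.}

\medskip
{\it Proof of Claim 2}\quad
The question is local on $Y$. Let $c:\Omega\to G$ be a section of $G\to X$ over an open set. It identifies the part of $\tX$ over $\Omega$ with $\Omega\times T$. It also identifies the part of $Y$ over $\Omega$ with $\Omega\times Y_0$, where $Y_0$ is the fibre over $B$. In these coordinates,
\[
D_\infty=D'\times Y_0,\qquad D_0=\Omega\times D'',\qquad p_1=1\times\kappa
\]
for a morphism $\kappa:Y_0-D''\to T$.

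Since $\cS$ is simple, $\operatorname{Lie}T$ acts semisimply on it. So $\cS$ is locally the external product of a perverse sheaf $E'$ on $\Omega-D'$ and a rank one local system on $T$. Hence $E=E'\boxtimes E''$. By the K\"unneth formula, both sides of (2.1) are the external product of the $*$-extension of $E'$ and the $!$-extension of $E''$. The other condition is checked in the same way.\quad$\Box$

\medskip
By Claim 1 we have $p_1^\dagger\cS_t=E_t$, up to the immaterial sign of $t$ in the Riemann-Hilbert correspondence. Smooth base change for $p_1$ and Claim 2 give
\[
R_y^!\,j_*\cS_t=p_*E_t^{(!,*)},\qquad R_y^*\,j_!\cS_t=p_*E_t^{(*,!)}.
\]
Theorem 2.3.1 provides a $K$-equivariant rational isomorphism between their $H^0$, with semisimple layers.

Apply the exact functor $\Gamma_{\lambda_0}$. By Proposition 3.3.3 and Theorem 3.1.1, we obtain a rational isomorphism $\La_P\to\La_{\bP}$ with completely reducible layers. By Lemma 1.3.1 (2), it is a multiple of $A(\bP|P)$. A scalar only shifts the filtration, so (1) is proved.

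Suppose that $\lambda$ is rational. Then $\cS$ is equivariant for the product of $K$ and a finite cover of $T$. So it is the intermediate extension of a local system with finite monodromy, and it underlies a pure Hodge module with complex coefficients. By Theorem 2.3.1, the Jantzen filtration is, up to a shift, the image under $\Gamma_{\lambda_0}$ of the weight filtration of $H^0R_y^!j_*\cS$. This object does not involve $\xi$, which proves (2).\QED

\subsection*{4.2\quad Endomorphisms}

\begin{st}{Lemma 4.2.1}
If $\langle\lambda,\beta^\vee\rangle\ne0$ for all $\beta\in\Delta(\fu)$, then $\End(\Ind_P\sigma)=\C$.
\end{st}

\pf
First let $\lambda$ be regular. Consider $\Ind_P$ on the modules with generalized infinitesimal character $-\lambda$. By Lemmas 3.3.1 and 3.2.1, it is the composite of $(\Gamma^L_\lambda)^{-1}$, $S\mapsto j_*\cS$, $R_y^!$ and $\Gamma_{\lambda_0}$. Each of these is fully faithful, and hence so is $\Ind_P$.

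In general, take a regular dominant $\mu_0\in X^*(T)$. Put $\mu=y\mu_0$ and $\lambda'=\lambda+\mu$, so that $\lambda'$ is regular. Let $\psi$ be the translation functor from $-\lambda'$ to $-\lambda$, and $\phi$ its adjoint. Let $\psi_L$ and $\phi_L$ be the corresponding functors for $L$. Then $\sigma=\psi_L\sigma'$ with $\sigma'=\Gamma^L_{\lambda'}(S)$.

Let $\nu$ be a weight of the irreducible $G$-module with extreme weight $\mu$. We use the basic lemma of the translation principle ([Knapp-Vogan 1995] Chapter VII). It says that $\lambda'-\nu\in W\lambda$ only for $\nu=\mu$, and that $\lambda+\nu\in W\lambda'$ only for $\nu=w\mu$ with $w\lambda=\lambda$.

By hypothesis, such a $w$ lies in $W_L$. So all these weights belong to the $L$-constituent with extreme weight $\mu$, and they have multiplicity one. The tensor identity for induced modules therefore gives $\psi\Ind_P=\Ind_P\psi_L$ and $\phi\Ind_P=\Ind_P\phi_L$. Using the regular case, we obtain
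\[
\End(\Ind_P\sigma)=\Hom(\Ind_P\sigma',\Ind_P\phi_L\sigma)=\Hom(\sigma',\phi_L\sigma)=\End(\sigma)=\C.
\]
\QED

\subsection*{4.3\quad Proof of Theorem 1.4.3}

For a rational isomorphism $A:\La\to\La'$, let $\ord A$ be the largest $k$ with $A\La\subset t^k\La'$. The nonzero layers have indices between $\ord A$ and $-\ord A^{-1}$, and both bounds are attained.

The difference $-\ord A-\ord A^{-1}$ is subadditive under composition. It is preserved by parabolic induction, which is exact and faithful. By the product formula of 1.3, it is at most $\sum\delta_\alpha$ for $A(\bP|P)$. So (1) follows from Theorem 1.4.1.

If $I_\alpha$ is irreducible, it has a single nonzero layer, and $\delta_\alpha=0$. Hence (2) follows from (1).

For (3), recall from 1.2 that the length of $\Ind_{P'}\sigma$ is the same for all $P'$ with Levi factor $L$. For suitable $P'$, this representation is induced from $I_\alpha$, or from $\Ind_{P\cap M}^M\sigma$. So the conditions are necessary.

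Conversely, assume the conditions. Choose $P'$ so that $\Ind_{P'}\sigma=\Ind_Q\tau$, where $Q$ has Levi factor $M$ and $\tau=\Ind_{P\cap M}^M\sigma$. This representation is completely reducible by (2). No root of the nilradical of $Q$ is singular for $\lambda$. So Lemma 4.2.1, applied to $(Q,\tau)$, shows that its endomorphisms are scalars. Hence it is irreducible.\QED

\section*{\S\,5.\quad Degenerate principal series of complex groups}

\subsection*{5.1\quad The criterion}

In this section $G$ itself is regarded as a real group, and $P=LU$ is a parabolic subgroup of $G$. For a character $a$ of $\fl$, consider the scalar generalized Verma module
\[
M_P(a)=U(\g)\otimes_{U(\mathfrak p)}\C_{a-\rho_P}.
\]
We write $\vee$ for the duality of the category $\mathcal O$. Let $\cL(M_1,M_2)$ be the bimodule of $\operatorname{ad}\g$-finite linear maps from $M_1$ to $M_2$. The representations induced from the characters of $P$ are
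\[
V_P(a,b)=\cL(M_P(a),M_P(b)^\vee),\qquad a-b\in X^*(L).
\]
Indeed, this is the $K$-finite dual of $M_P(a)\otimes M_P(b)$. Exchanging $a$ and $b$ twists it by an automorphism. The deformation of 1.3 is $(a+t\xi,b+t\xi)$, up to the sign of $t$.

Let $\alpha$ be a reduced root of the center of $\fl$, of either sign. Let $M^\alpha(a)$ be the scalar generalized Verma module of $\fl_\alpha$ for the maximal parabolic subalgebra whose nilradical contains $\alpha$. Its reducibility is decided by a finite sum ([Jantzen 1977]; [Matumoto 2006] Theorem 2.2.11 of the arXiv version). Jantzen's Satz 3 also shows that $M_P(a)$ is irreducible if and only if $M^\alpha(a)$ is irreducible for all $\alpha\in\Sigma(P)$.

We call $a$ and $b$ {\it linked} if $M^\alpha(a)$ and $M^\alpha(b)$ are both reducible for some $\alpha$. Let $d$ be the degree of the moment map from $T^*(G/P)$ onto the closure of the Richardson orbit. It depends only on $L$ ([Borho-Kraft 1979]).

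\begin{st}{Theorem 5.1.1}
(1) If $a$ and $b$ are linked, then $V_P(a,b)$ is reducible.

(2) Suppose that they are not linked, and choose $P$ so that $\langle a-b,\alpha\rangle\ge0$ for all $\alpha\in\Sigma(P)$. Then $V_P(a,b)$ is a direct sum of at most $d$ irreducible representations, each of Gelfand-Kirillov dimension $2\dim\fu$.

(3) If the moment map is birational, then $V_P(a,b)$ is irreducible if and only if $a$ and $b$ are not linked.
\end{st}

Part (3) applies, for example, to all even parabolic subgroups.

\subsection*{5.2\quad Proof of Theorem 5.1.1}

The following is a form of the translation principle of [Vogan 1988], as used in [Matumoto 2006].

\begin{st}{Lemma 5.2.1}
Suppose that $M^\alpha(b)$ is reducible and $\langle a-b,\alpha\rangle\ge0$. Then $M^\alpha(b)$ is a direct summand of $M^\alpha(a)\otimes F$ for a finite-dimensional module $F$, and $M^\alpha(a)$ is reducible.
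\end{st}

\pf
Compare the Casimir eigenvalues on the highest weight vector and on a proper singular vector of $M^\alpha(b)$. This shows that $\langle b,\alpha\rangle$ is real and positive.

Let $F$ be the irreducible $\fl_\alpha$-module with lowest weight $b-a$. Then $M^\alpha(a)\otimes F$ has a filtration by generalized Verma modules, one of which is $M^\alpha(b)$. For each of the others, the infinitesimal character has a strictly larger component along $\alpha$, and a component on $[\fl,\fl]$ of norm at least $|\rho_L|$. So $M^\alpha(b)$ is a generalized eigenspace of the Casimir operator.

If $M^\alpha(a)$ were irreducible, it would be self-dual. Then this eigenspace would be a self-dual highest weight module, and hence irreducible.\QED

We prove (1). By symmetry, we may assume $\langle a-b,\alpha\rangle\ge0$ for a root $\alpha$ which links $a$ and $b$. Let $Q$ be the irreducible quotient of $M^\alpha(b)$. By Lemma 5.2.1, $\cL(M^\alpha(a),Q)$ is a nonzero submodule of $\cL(M^\alpha(a),M^\alpha(b)^\vee)$.

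Since $M^\alpha(b)$ is free of rank one over a domain, its proper quotient $Q$ has smaller Gelfand-Kirillov dimension. The submodule is killed on the left by the annihilator of $Q$. So it has smaller Gelfand-Kirillov dimension than the whole induced representation, and it is proper. By Theorem 1.4.3 (3), $V_P(a,b)$ is reducible.

We prove (2). Let $\alpha\in\Sigma(P)$. By Lemma 5.2.1, both $M^\alpha(b)$ and $M^{-\alpha}(a)$ are irreducible. Hence $M_P(b)$ and $M_{\bP}(a)$ are irreducible. By the Chevalley involution, so is $M_P(-a)$. Therefore
\[
V_P(a,b)=\cL(M_P(a),M_P(b)),\qquad V_{\bP}(a,b)=\cL(M_P(-b),M_P(-a))^{\rm op}.
\]
Here op exchanges the two sides by the principal anti-automorphism. The same identities hold for the deformed modules.

The bimodule $\cL(M_P(a),M_P(b))$ is the space of global differential operators between the corresponding twisted line bundles on $G/P$. Taking formal adjoints identifies it with $\cL(M_P(-b),M_P(-a))^{\rm op}$. So the lattices $\La_P$ and $\La_{\bP}$ are isomorphic. By Lemma 1.3.1 (2), there is only one Jantzen layer. By Theorem 1.4.1, $V_P(a,b)$ is completely reducible.

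A nonzero sub-bimodule maps $M_P(a)$ onto the irreducible module $M_P(b)$. So its left annihilator is that of $M_P(b)$, and its associated variety is the closure of the Richardson orbit.

Now filter the differential operators by their order. The associated graded module embeds in the sections of a line bundle on $T^*(G/P)$. These sections form a finitely generated $\C[\g^*]$-module of generic rank $d$ on the Richardson orbit. Each summand contributes at least one to the multiplicity along this orbit. So there are at most $d$ summands.

Finally, (3) follows from (1) and (2), since the length of $V_P(a,b)$ depends on $P$ only through $L$.\QED

\subsection*{References}
{\small\parindent0pt\parskip3pt

{\sf [Andersen-Lauritzen 2003]} H. H. Andersen and N. Lauritzen, Twisted Verma modules, in: Progr. Math. 210, 1--26.

{\sf [Beilinson 1987]} A. Beilinson, How to glue perverse sheaves, in: Lecture Notes in Math. 1289, 42--51.

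{\sf [Beilinson-Bernstein 1981]} A. Beilinson and J. Bernstein, Localisation de $\g$-modules, {\it C. R. Acad. Sci. Paris} {\bf 292}, 15--18.

{\sf [Beilinson-Bernstein 1983]} A. Beilinson and J. Bernstein, A generalization of Casselman's submodule theorem, in: Progr. Math. 40, 35--52.

{\sf [Beilinson-Bernstein 1993]} A. Beilinson and J. Bernstein, A proof of Jantzen conjectures, {\it Adv. Soviet Math.} {\bf 16}, Part 1, 1--50.

{\sf [Beilinson-Bernstein-Deligne 1982]} A. Beilinson, J. Bernstein and P. Deligne, Faisceaux pervers, {\it Ast\'erisque} {\bf 100}.

{\sf [Beilinson-Ginzburg 1999]} A. Beilinson and V. Ginzburg, Wall-crossing functors and $\mathcal D$-modules, {\it Represent. Theory} {\bf 3}, 1--31.

{\sf [Borho-Kraft 1979]} W. Borho and H. Kraft, \"Uber Bahnen und deren Deformationen bei linearen Aktionen reduktiver Gruppen, {\it Comment. Math. Helv.} {\bf 54}, 61--104.

{\sf [Chen-Gaitsgory-Yom Din 2017]} T.-H. Chen, D. Gaitsgory and A. Yom Din, On the Casselman-Jacquet functor, arXiv:1708.04046.

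{\sf [Davis-Mason-Brown 2025]} D. Davis and L. Mason-Brown, Hodge theory, intertwining functors, and the Orbit Method for real reductive groups, arXiv:2503.14794.

{\sf [Davis-Vilonen 2022]} D. Davis and K. Vilonen, Mixed Hodge modules and real groups, arXiv:2202.08797.

{\sf [Drinfeld 2001]} V. Drinfeld, On a conjecture of Kashiwara, {\it Math. Res. Lett.} {\bf 8}, 713--728.

{\sf [Droschl 2026]} J. Droschl, Generalized Jantzen filtration, hyperbolic restriction, and characteristic cycles, arXiv:2608.29312.

{\sf [Eberhardt-Romanov 2024]} J. N. Eberhardt and A. Romanov, Two proofs of a Jantzen conjecture for Whittaker modules, arXiv:2407.16330.

{\sf [Fujita-Hernandez 2024]} R. Fujita and D. Hernandez, Monoidal Jantzen filtrations, arXiv:2402.13544.

{\sf [Gaitsgory 2007]} D. Gaitsgory, On de Jong's conjecture, {\it Israel J. Math.} {\bf 157}, 155--191.

{\sf [Jantzen 1977]} J. C. Jantzen, Kontravariante Formen auf induzierten Darstellungen halbeinfacher Lie-Algebren, {\it Math. Ann.} {\bf 226}, 53--65.

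{\sf [Katz 2012]} N. Katz, ``Convolution and Equidistribution'', Ann. of Math. Studies 180.

{\sf [Knapp-Vogan 1995]} A. W. Knapp and D. A. Vogan, ``Cohomological Induction and Unitary Representations'', Princeton University Press.

{\sf [Luo 2019]} C. Luo, Muller type irreducibility criterion for generalized principal series, arXiv:1903.07278.

{\sf [Matumoto 2006]} H. Matumoto, The homomorphisms between scalar generalized Verma modules associated to maximal parabolic subalgebras, {\it Duke Math. J.} {\bf 131}, 75--118; arXiv:math/0309454.

{\sf [Matumoto 2014]} H. Matumoto, On the homomorphisms between scalar generalized Verma modules, {\it Compos. Math.} {\bf 150}; arXiv:1205.6748.

{\sf [Mochizuki 2007]} T. Mochizuki, Asymptotic behaviour of tame harmonic bundles and an application to pure twistor $D$-modules, {\it Mem. Amer. Math. Soc.} {\bf 185}.

{\sf [Saito 1990]} M. Saito, Mixed Hodge modules, {\it Publ. Res. Inst. Math. Sci.} {\bf 26}, 221--333.

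{\sf [Speh-Vogan 1980]} B. Speh and D. A. Vogan, Reducibility of generalized principal series representations, {\it Acta Math.} {\bf 145}, 227--299.

{\sf [Vogan 1988]} D. A. Vogan, Irreducibility of discrete series representations for semisimple symmetric spaces, in: Adv. Stud. Pure Math. 14.

{\sf [Vogan-Wallach 1990]} D. A. Vogan and N. R. Wallach, Intertwining operators for real reductive groups, {\it Adv. Math.} {\bf 82}, 203--243.

{\sf [Wallach 1992]} N. R. Wallach, ``Real Reductive Groups II'', Academic Press.

{\sf [Xiao 2021]} W. Xiao, Jantzen conjecture for singular characters, arXiv:2106.14216.
}

\end{document}
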